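\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmn}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sn}{sn}

\title[The X-ray transform on non-trapping spaces]{The X-ray transform and lens rigidity on non-trapping spaces: a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\ge3$ we construct a non-trapping metric on $\R^n$, Euclidean outside a compact set, whose geodesic X-ray transform annihilates an infinite-dimensional space of compactly supported smooth functions. Arbitrarily close to it there are inequivalent pairs of metrics with equal lens data. Thus both injectivity and lens rigidity fail in the class of non-trapping manifolds with strictly convex boundary.

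Perfect focusing lets one perturbation cancel another, but it tends to trap geodesics. We use it in all directions outside a thin band, and we produce the missing cancellation on the band as an exact finite product of commutators.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact Riemannian manifold of dimension $n$ with strictly convex boundary. Suppose that it is \emph{non-trapping}, so that each geodesic reaches $\partial M$ in finite time. The geodesic X-ray transform assigns to a symmetric $m$-tensor $f$ its integrals
\[
If(\gamma)=\int_\gamma f(\dot\gamma,\dots,\dot\gamma)
\]
over the maximal geodesics. It kills the potential tensors $d^su$, where $u|_{\partial M}=0$ and $d^s$ is the symmetrized covariant derivative. It is called s-injective if it kills nothing else; for functions this is injectivity.

The case $m=2$ is the linearization of the lens rigidity problem. The \emph{lens data} of $g$ give, for each geodesic entering $M$, its exit point, exit direction and length. The metric is \emph{lens rigid} if these data determine it up to a diffeomorphism fixing $\partial M$. There are counterexamples with trapped geodesics \cite{CK,CH}. Two long-standing conjectures say that trapping is the only obstruction: on a non-trapping manifold with strictly convex boundary, $I$ should be s-injective and $g$ should be lens rigid. See \cite{PSU,IM,SUVZ} for these problems and their history.

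All positive results in dimension $n\ge3$ use a further hypothesis. Without conjugate points, which is the setting of Michel's conjecture \cite{Mi}, injectivity on functions goes back to Mukhometov \cite{Mu}. Under restrictions on conjugate points, Stefanov and Uhlmann \cite{SU} proved local rigidity near generic metrics, and Vargo \cite{Va} proved rigidity among analytic metrics. For surfaces, Pestov and Uhlmann \cite{PU} proved Michel's conjecture, and Alexakis and Lassas \cite{AL} have announced lens rigidity with conjugate points allowed. In higher dimensions the main result that allows conjugate points is the following.

\begin{thm}[Uhlmann and Vasy \cite{UV}; Stefanov, Uhlmann and Vasy \cite{SUV}]
If $n\ge3$ and $(M,g)$ satisfies the convex foliation condition, then $I$ is injective on functions and $g$ is lens rigid.
\end{thm}

The picture on asymptotically conic spaces is similar. Guillarmou, Lassas and Tzou \cite{GLT} treat non-trapping metrics without conjugate points. Vasy and Zachos \cite{VZ} for functions, and Jia and Vasy \cite{JV} for tensors, invert the transform near infinity, and a convex foliation then carries the inversion into the interior. Such a foliation need not exist, even without conjugate points \cite{Am,La}, so one would like to assume only that the metric is non-trapping.

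We show that this is impossible, even when the end is exactly Euclidean. Both conjectures are false in every dimension $n\ge3$.

\begin{thm}\label{thm:linear}
Let $n\ge3$. There is a smooth non-trapping metric $g_0$ on $\R^n$, Euclidean outside a compact set, and there are four disjoint flat balls $B_1,\dots,B_4$ of equal radius, with the following property. Let $\rho_i$ be the distance from the center of $B_i$, and let $f_0$ be any smooth radial function compactly supported in a ball of that radius. Then
\[
f=f_0(\rho_1)-f_0(\rho_2)-f_0(\rho_3)+f_0(\rho_4)
\]
integrates to zero over every geodesic. On a large Euclidean ball $M$, the kernel of $I$ modulo potential tensors is infinite-dimensional for every even $m\ge0$.
\end{thm}

\begin{thm}\label{thm:lens}
Let $h$ be a smooth radial function as above, with $h(0)=0$. Define $g_1$ from $g_0$ by replacing $d\rho_1^2$ with $(1+h)^2d\rho_1^2$ in $B_1$, and $d\rho_3^2$ with $(1-h)^2d\rho_3^2$ in $B_3$. Define $g_2$ in the same way using $B_2$ and $B_4$. If $h\ne0$ is small in $C^\infty$, then $(M,g_1)$ and $(M,g_2)$ are non-trapping, have strictly convex boundary and have the same lens data, but no isometry between them fixes $\partial M$.
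\end{thm}

\begin{rmk}
These metrics have many conjugate points and are not analytic. In particular they say nothing about Michel's conjecture. We make no claim about tensors of odd rank.
\end{rmk}

The starting point is that on the round sphere a perturbation near a point can be undone near an image of that point. We build a non-trapping guide that keeps this property for all directions outside a thin band around an equator. The geodesics in the band are led out of the guide, squeezed into a narrow cone, and sent through the same perturbations again, many times. Each return applies a commutator to them. We arrange that the product of these commutators exactly compensates for moving the perturbations from $B_1,B_3$ to $B_2,B_4$. As the band is thin, each return can use a fresh cone of directions, and this prevents trapping.

Several ingredients are borrowed. The Abel inversion for radial lenses is classical \cite{Lu}, as are the Zoll spheres \cite[Chapter 4]{Be}. The use of displacement and commutators to localize a map comes from the theory of transformation groups \cite{Ep,Ba}. Lemma~\ref{lmn:dense} is an analogue for lenses of Glutsyuk's density theorem for billiard reflections \cite{Gl}. Burago and Ivanov \cite{BI} realize symplectic perturbations of lens maps exactly by Finsler metrics; the difficulty here is to get exact identities with Riemannian ones. The cancellation of singularities at conjugate points is studied in \cite{MSU,HU}, and Boman \cite{Bo} gave a non-injective transform with a smooth weight.

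Section~\ref{sec:optics} describes the components from which the metric is assembled. Section~\ref{sec:algebra} proves the commutator identity. Section~\ref{sec:hub} constructs the guide containing the four balls. In Section~\ref{sec:network} we connect the components without creating trapped geodesics, and prove both theorems.

\section{The optical components}\label{sec:optics}

\subsection{Lenses and twists}
Let $\cL=\{(v,y):|v|=1,\ y\perp v\}$ be the space of oriented lines $y+\R v$ in $\R^n$. The lines with $y=0$ form the \emph{pencil}. A line lies \emph{over} $E\subset\Sp^{n-1}$ if $v\in E$, and a \emph{cap} is a ball in $\Sp^{n-1}$. We normalize the symplectic form of $\cL\cong T^*\Sp^{n-1}$ so that a function $a(v)$ generates the flow $(v,y+t\nabla a)$. Put $e=e_n$ and $\zeta=v\cdot e$. Then $\zeta$ generates the translations $\tau_t$ by $te$.

The reversal $\iota(v,y)=(-v,y)$ is antisymplectic and commutes with Euclidean motions. If a family of geodesics transforms lines by a map $\Phi$, the reversed family transforms them by
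\[
\Phi^*=\iota\Phi^{-1}\iota .
\]

Let $\rho$ be the distance from a point $c$ of $\R^n$ or $\Sp^n$, and let $\sn\rho$ be $\rho$ or $\sin\rho$ accordingly. The \emph{lens} with center $c$ and profile $h$ is the metric
\[
(1+h(\rho))^2d\rho^2+\sn^2\!\rho\,d\omega^2 .
\]
Here $h>-1$ is smooth in $\rho^2$, vanishes at $0$, and has compact support, contained in $\rho<\pi/2$ on the sphere. A geodesic with angular momentum $d$ about $c$ emerges from the lens rotated about $c$, in its own plane, by the angle
\begin{equation}\label{eq:angle}
\varphi(d)=2\int_{\sn\rho>d}\frac{d\cdot h(\rho)}{\sn\rho\,\sqrt{\sn^2\!\rho-d^2}}\,d\rho .
\end{equation}
We call this map a \emph{twist} about $c$. Since \eqref{eq:angle} is linear in $h$, the profile $-h$ gives exactly the inverse twist. Every twist satisfies $S^*=S$. In $\R^n$ the twists are the time-one maps of the Hamiltonians $A(d_c)$, where $A\in C_c^\infty(\R)$ is even and $d_c$ is the distance from $c$ to the line.

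\begin{lmn}\label{lmn:abel}
Let $\varphi$ be smooth, odd and supported in $[-R,R]$, with $R<1$ on the sphere. Then \eqref{eq:angle} has a solution $h$, smooth in $\rho^2$ and zero at $0$, which is supported in $\sn\rho\le R$ and satisfies $|h|\le R\sup|\varphi'|$.
\end{lmn}

\begin{proof}
With $b=\sn\rho$, Abel's inversion formula gives
\[
h=-\sn'\!\rho\;\frac{b^2}{\pi}\int_b^\infty\Big(\frac{\varphi(x)}x\Big)'\frac{dx}{\sqrt{x^2-b^2}} .
\]
The bound follows from $|(\varphi/x)'|\le2\sup|\varphi'|/x$.
\end{proof}

The product of a planar lens with $\R^{n-2}$ defines a \emph{twist about an axis} of codimension two. It acts on the lines not parallel to the axis. A line at distance $d$ from the axis is rotated by $\varphi(d)$. It is also translated along the axis in proportion to the extra length of its planar projection, which is $d\cdot\varphi(d)+\int_d^\infty\varphi$. We can make $\varphi$ a nonzero constant, and this extra length zero, on an interval of positive $d$, with $\varphi$ supported in any larger interval. For such $d$ the twist is locally an exact rotation.

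A \emph{piece} is a non-trapping metric on $\R^n$ that is Euclidean outside a compact set. Its \emph{strength} is the largest Euclidean angle between two tangent vectors of one geodesic. A lens has strength $O(\sup|h|)$. A perturbation of size $\theta$ in $C^1$ on the unit ball has strength $O(\theta)$. Strength does not change under scaling.

Suppose that $m$ pieces of strength $\le\theta$ are supported in convex sets of diameter $\le D$ and mutual distance $\ge D'$. If $\theta$ is small in terms of $m$ and $D/D'$, then together they form a piece of strength $\le m\theta$. Indeed, up to its first return to one of the sets a geodesic turns by at most $m\theta$. Between the two visits it is therefore too close to that set to meet another one. So it is straight there, and cannot return.

A \emph{letter} is a twist of $\cL$, about a point or an axis, or an orientation-preserving motion, given as the time-one map of a one-parameter group of such maps. Consider a compact set of lines over a small cap, none parallel to the axis if there is one. On this set a sufficiently small fractional power of a letter is produced by a piece of arbitrarily small strength. For a twist about an axis, cut off the product metric far from these lines. For a motion, interpolate between it and the identity across a slab transversal to the lines, pull back the Euclidean metric, and cut off in the same way.

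\subsection{Grafting and rewinding}
Let $\gamma$ be a geodesic segment in a manifold $(N,G)$ of dimension $n$, with $G$ flat near its ends. Let $\Gamma\subset\R^n$ be an embedded curve of the same length, straight near its ends. Identify thin tubes around $\gamma$ and $\Gamma$, using Fermi coordinates on $N$ and a normal frame of $\Gamma$ that is constant on its straight parts. The two metrics then agree on $\Gamma$. To \emph{graft} $\gamma$ along $\Gamma$ with radius $\varepsilon$ is to use $G$ within distance $\varepsilon$ of $\Gamma$ and the Euclidean metric beyond $2\varepsilon$, with a cutoff in between. Nothing changes near the ends. The new Christoffel symbols are bounded as $\varepsilon\to0$, and they are $O(\varepsilon)$ along the straight parts.

Fix $p\in\Sp^n$. A \emph{core} of radius $r_0\le1$ is a lens at $p$ with profile $h=(\cos\rho-1)\chi(\rho/r_0)$, where $\chi$ is a fixed cutoff. Near $p$ it is flat, with Euclidean coordinates $\omega\sin\rho$. It is $O(r_0)$-close to the round metric in $C^1$. An \emph{anticore} is a lens with profile $-h$. We identify great circles passing near $p$ with lines near the pencil, by matching the angular momentum and the direction at the closest point. Leaving or entering the flat part of the core is then a twist $H$ about the origin, with half the angle \eqref{eq:angle}. An anticore at $p$ or $-p$ acts by $H^{-2}$.

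A sphere with a core at $p$ and an anticore at $-p$ therefore returns every line near the pencil to itself. This is a Zoll sphere. Fix one, scale it so that a closed geodesic through $p$ has length $l$, and graft this geodesic along a segment with radius $C\theta l$. We call the result a \emph{rewinder} of aperture $\theta$. Lines within angle $\theta$ and distance $\theta l$ of the segment at its initial point are reproduced exactly at its endpoint. The rewinder is rotationally symmetric about the segment and has strength $O(\theta)$. It is Euclidean within $c_0l$ of the two ends, for a fixed $c_0>0$.

\subsection{The cells}\label{sec:cells}
Let $\eta>0$ be small. A \emph{beam} with axis $u$ and aperture $\theta\le3\eta$ is a compact set of lines, close enough to the pencil, over the cap of radius $\theta$ about $u$. A \emph{cell} is a piece with two positively oriented Euclidean frames, called entry and exit. It \emph{realizes} a map $\Phi$ on a beam if the geodesic running along $\gamma$ near the origin of the entry frame later runs along $\Phi\gamma$ near the origin of the exit frame. We use three kinds of cells.

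\emph{Slots.} Put two rewinders of a fixed large length end to end. In the unit ball about their common endpoint we may insert any piece of strength $\le\eta$. The cell realizes the map that this piece produces. A sequence of slots realizes a letter, with any sufficiently small unit of length. By Lemma~\ref{lmn:abel}, a slot also realizes any twist about the origin near the pencil.

\emph{Tubes.} Suppose that a map preserving the pencil is produced by the geodesics of some manifold running between two flat balls. Grafting one of them along a segment realizes the map on beams of small aperture $\theta$. The strength is $O(\theta)$, uniformly over compact families of geodesics.

\emph{Folds.} For $0<\beta\le\eta$, a \emph{fold} about $u$ with hole $\beta$ is a diffeomorphism, defined near the pencil over the $3\eta$-cap about $u$, with three properties. It maps the pencil into the pencil. It is the identity over the open $\beta$-cap. Its image lies over the $3\beta$-cap.

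\begin{lmn}
For every $\beta$ there is a fold which, together with its inverse, is realized by cells of strength $O(\eta)$, uniformly in $\beta$.
\end{lmn}

\begin{proof}
In a plane containing $\R u$, describe a line by its signed distances from the points $u$ and $2u$. The pencil consists of the lines $(x,2x)$, where $x$ is the sine of the angle with $u$. Choose an odd function $\psi$ with $\psi(x)=x$ for $|x|\le\beta$, with $\psi(3\eta)\le2\beta$, and with $\beta/(4\eta)\le\psi'\le1$. A twist about $u$ maps $(x,2x)$ to $(x,2\psi(x))$, and a twist about $2u$ maps this to $(\psi(x),2\psi(x))$. Both angles vanish for $|x|\le\beta$. After a cutoff, the first angle has support of size $O(\eta)$ and derivative $O(1)$. The second has support of size $O(\beta)$ and derivative $O(\eta/\beta)$. By Lemma~\ref{lmn:abel} both profiles are $O(\eta)$. The two lenses followed by a rewinder realize the fold. For the inverse, use the opposite profiles in the opposite order, with a rewinder after each.
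\end{proof}

A \emph{collimator} of size $\varepsilon$, for a beam with axis $u$ and aperture $\theta$, is a lens centered at $\varepsilon u$ with $\varphi(d)=\arcsin(d/\varepsilon)$ for $d\le\varepsilon\theta$. We cut off $\varphi$ by $d=2\varepsilon\theta$, so the strength is $O(\theta)$ for every $\varepsilon$. The collimator turns the pencil over the cap into lines parallel to $\R u$ and within $\varepsilon$ of it.

We equip each cell with a collimator in its exit frame and an inverse collimator in its entry frame. The forward axis of the outgoing beam and the backward axis of the incoming beam are the \emph{ports} of the cell. A cell is \emph{weak} if, so equipped, it has strength $<1/10$ for all small $\varepsilon$. We fix $\eta$, depending only on $n$, so small that slots and folds are weak and that the estimate in Lemma~\ref{lmn:hub} below holds. Tubes are weak when their aperture is small enough.

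\section{The commutator identity}\label{sec:algebra}

A diffeomorphism of $\cL$ is \emph{elementary} if over every cap of radius $2\eta$ it equals a product of letters with the following property. Along the path from the identity that the product defines, directions change by less than $\eta$ and do not become parallel to the axes involved. On a beam of aperture $\le\eta$, an elementary map and its inverse are realized by sequences of slots.

In this section $S_1$ and $S_2$ are the twists about $0$ and $e$ with the same small profile $h$, supported in $\rho\le\mu/3$. We write $S$ for either of them, and $S_\sigma=\sigma^{-1}S\sigma$ for $\sigma\in SO(n)$.

Fix $\psi_0\in C_c^\infty(0,6)$ equal to $1$ on $[1,5]$. Given a direction $v_0$ and numbers $\nu,Y,D>0$, choose $u$ at angle $3\nu$ from $v_0$. Let $Z$ be the twist about $Du$ with angle
\begin{equation}\label{eq:Z}
\varphi(d)=\frac YD\,\psi_0\Big(\frac d{\nu D}\Big).
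\end{equation}
As $D\to\infty$, it converges on compact sets to a map preserving $v$. The limit displaces $y$ by $Y(1+O(\nu))$ over the $2\nu$-cap about $v_0$, and it is the identity off the $9\nu$-caps about $\pm v_0$. For large $D$ we can thus define a diffeomorphism $X$ by
\begin{equation}\label{eq:X}
X=Z^{-1}S_\sigma^{-1}ZS_\sigma\ \text{ over the $10\nu$-cap about }v_0,\qquad X=\Id\ \text{ elsewhere.}
\end{equation}
Its support is bounded independently of $D$.

\begin{defn}
An \emph{operation} is an expression $LX^{\pm1}L^{-1}$, regarded as a function of $S$, where $X$ is given by \eqref{eq:X} and $L$ is a product of elementary maps. Its \emph{port direction} is $\sigma v_0$.
\end{defn}

\begin{prop}\label{prop:algebra}
There are $\mu,\Lambda>0$, depending only on $n$, with the following property. Given $\Lambda_0$, let $\delta$ be small, let $0<\alpha<\delta$, and let $\nu$ be small in terms of $\alpha$. Then there are two finite sequences of operations, whose data do not depend on $D$ or $h$, with products $Q^-(S)$ and $Q^+(S)$, such that for large $D$ and small $h$:
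\begin{enumerate}
\item[(i)] $Q^\pm(S_2)=\Id$. The map $Q=Q^-(S_1)$ satisfies $Q^+(S_1)=\iota Q\iota$ and
\begin{equation}\label{eq:main}
QS_1Q^*=S_2\quad\text{over }|\zeta|\le\delta .
\end{equation}
\item[(ii)] For an operation in $Q^\pm$ we have $|\zeta(v_0)|\le\Lambda\delta$, and $L$ maps the lines over the $10\nu$-cap about $v_0$ to lines over the interior of the band
\[
E^\pm=\{-\alpha\le\pm\zeta\le\Lambda\delta\}.
\]
Products of consecutive factors of $L$, and their inverses, change directions by at most $\Lambda(|\zeta|+\delta)$.
\item[(iii)] The port directions of all the operations are $\Lambda_0\nu$-separated, and lie within $1/30$ of $v_*=(e_1+e)/\sqrt2$.
\end{enumerate}
\end{prop}

The proof needs two lemmas. The first approximates Hamiltonian flows, and the second does so while keeping an exact translation near the pencil.

\subsection{Approximation by twists}
We use the product formula: if $w_t=\Id+t\mathsf H_F+o(t)$ uniformly, where $\mathsf H_F$ is the Hamilton field of $F\in C_c^\infty$, then $w_{t/N}^N\to\exp(t\mathsf H_F)$ uniformly for bounded $t\ge0$.

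\begin{lmn}\label{lmn:dense}
Let $U\subset\cL$ be open and connected. Every $F\in C_c^\infty(U)$ with $\int F=0$ is in the closure of the span of functions $k$ of the following kind. There are products $w_t$ of a fixed number of twists about points, each tending to $\Id$ as $t\to0$, such that $w_t=\Id+t\mathsf H_k+o(t)$ and $w_t$ is supported in an arbitrarily small ball in $U$.
\end{lmn}

\begin{proof}
Let $\mathfrak g$ be the Lie algebra generated by the functions $A(d_c)$ under the Poisson bracket. We first show that $\mathfrak g$ is dense in the smooth functions over any open hemisphere. Its closure contains $e^{-|y|^2}$. Since $D^{-2}d_{Du}^2\to1-(u\cdot v)^2$ as $D\to\infty$, the closure contains the even polynomials in $v$, and hence every $a(v)$. The bracket with $a$ is $\pm\nabla a\cdot\partial_y$. The identity $2\chi\,(da)^2=2\,d(\chi a)\,da-d\chi\,d(a^2)$ shows that every symmetric tensor field of rank $\ge2$ is a finite sum of products of differentials. So, in an orthonormal trivialization, the closure contains $\chi(v)\partial_y^\beta e^{-|y|^2}$ for all $\chi$ and all $|\beta|\ge2$.

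Let $T$ be a compactly supported distribution annihilating these functions. Pair it with $\chi$ in $v$, and convolve with $e^{-|y|^2}$. The result is analytic, decays at infinity, and has no Taylor terms of order $\ge2$ at $0$. So it vanishes, and $T=0$. This proves the density of $\mathfrak g$.

Call an iterated bracket of $m$ generators \emph{local} if the intersection of their supports lies in a small ball in $U$. The corresponding iterated commutator of their flows, at time $t^{1/m}$, is a family $w_t$ as in the statement.

Every $z\in U$ has a local bracket $k$ with $dk(z)\ne0$. Indeed, the differentials of the $d_c^2$ at $z$ are the forms $w\cdot(dy+t\,dv)$ with $w\perp v$ and $t\in\R$. The bracket of two of them is $\pm(t-t')\,w\cdot w'$. So we can choose among the $d_c^2$ coordinates $u_1,\dots,u_m$ near $z$, where $m=2n-2$, with $\{u_j,u_1\}(z)\neq0$ for $j>1$. Take
\[
k=\{A_m(u_m),\dots\{A_2(u_2),A_1(u_1)\}\dots\},
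\]
where near $z$ we have $A_1=(u_1-u_1(z))^m$ and $A_j=u_j$ for $j>1$, and all the $A_j$ have small support. To exclude other common points of the level sets, we may append finitely many further functions $u_j$ of the same kind, increasing $m$. Then $k$ is local and $dk(z)\ne0$. Brackets of $k$ with elements of $\mathfrak g$ are sums of local brackets. By the density of $\mathfrak g$, their differentials span $T_z^*\cL$.

Finally let $T\in\mathcal D'(U)$ annihilate all local brackets. For each local $k$, the compactly supported distribution $\{k,T\}$ annihilates $\mathfrak g$, so it is zero. Hence $dT=0$ and $T$ is constant. The Hahn--Banach theorem finishes the proof.
\end{proof}

Let $E\subset\Sp^{n-1}$ be open and connected, and let $a\in C_c^\infty(E)$. Apply the lemma and the product formula to $a(v)\psi(y/R)$, where $R$ is large and $\psi$ is radial, compactly supported, equal to $1$ near $0$, and of integral zero. We obtain an elementary map with compact support over $E$. It changes directions as little as we wish, and on a given compact set it is as close as we wish to $(v,y+\nabla a)$. We call it a \emph{shift by $a$}.

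\begin{lmn}\label{lmn:cutoff}
Let $\chi\in C_c^\infty([0,3\mu))$ equal $1$ on $[0,2\mu]$. For large $M$, the time-$1/M$ flow of $\chi(|y|)\zeta$ is a uniform limit of elementary maps $\Theta$ that commute with $\iota$, are supported in $|y|\le3\mu$, and equal $\tau_{1/M}$ on $|y|\le\mu/2$.
\end{lmn}

\begin{proof}
Let $z$ be a line with $|y|\le\mu$. Choose a two-plane containing $e$ and the direction of $z$, and an axis orthogonal to it that misses $z$. Let $R$ be the rotation by a small angle $\theta$ about this axis. Lemma~\ref{lmn:dense} gives a product $w$ of small twists, supported in a small ball about $z$, such that $z$ and $w^{-1}z$ are at different distances from the axis. Let $T$ be a twist about the axis, with profile proportional to $\theta$, which equals $R$ near $z$ and $\Id$ near $w^{-1}z$. Then $k=TwT^{-1}w^{-1}$ is supported near $\supp w$. It equals $R$ on a neighborhood of $z$ that does not depend on the small angle $\theta$. The symplectic map
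\[
N=R\,(k\,\iota k\iota)^{-1}
\]
commutes with $\iota$, is the identity near $z$, equals $R$ for $|y|\ge3\mu/2$, and tends to $\Id$ as $\theta\to0$.

Cover $\{|y|\le\mu\}$ by finitely many such neighborhoods, with maps $N_1,\dots,N_m$, and then fix a small $\theta$. Starting from $\Phi=\tau_t$, substitute successively, for $j=1,\dots,m$,
\[
\Phi\longmapsto \Phi\,(N_j\Phi^{-1}N_j^{-1})\,\Phi\,(N_j^{-1}\Phi^{-1}N_j).
\]
For small $t$ all these maps move points very little. Up to a slight shrinking of the regions, each step gives the identity wherever $N_j$ or $\Phi$ was the identity. Where $N_j$ is a rotation, it turns $\tau_t$ into $\tau_{ct}$, with $c=2-2\cos\theta$. So the final family $\Phi_t$ is the identity near $\{|y|\le\mu\}$ and equals $\tau_{c^mt}$ for $|y|\ge2\mu$.

The family $P_t=\tau_t\Phi_{t/c^m}^{-1}$ commutes with $\iota$. It equals $\tau_t$ near $\{|y|\le\mu\}$ and $\Id$ for $|y|\ge2\mu$. On Hamiltonians at $t=0$ the substitution acts by $F\mapsto2F-F\circ N_j-F\circ N_j^{-1}$. So the Hamiltonian $F_0$ of $P_t$ at $t=0$ is odd under $\iota$, equals $\zeta$ near $\{|y|\le\mu\}$, and vanishes for $|y|\ge2\mu$.

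The difference $\chi\zeta-F_0$ is odd, so its integral is zero. It is supported in the shell $\mu<|y|<3\mu$, which is connected because $n\ge3$. Approximate it by Lemma~\ref{lmn:dense}, take odd parts, and use the families $w_t\,\iota w_t\iota$. This gives a family $W_t$, supported in the shell and commuting with $\iota$, whose Hamiltonian is as close to $\chi\zeta-F_0$ as we wish. Take $\Theta=(P_tW_t)^l$, with $t=1/(Ml)$ and $l$ large. For $1/M<\mu/2$ it equals $\tau_{1/M}$ on $|y|\le\mu/2$.

Over a cap of radius $2\eta$, each map $k$ or $\iota k\iota$ is either trivial or has its axis nearly orthogonal to the cap. An initial segment of the product $\Theta$ consists of a map close to the flow and one incomplete factor. That factor changes directions by less than $\eta/2$ if the maps $w$, and then $\theta$, were chosen small enough. So $\Theta$ is elementary for large $M$.
\end{proof}

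\subsection{Proof of Proposition~\ref{prop:algebra}}
\emph{Step 1: factoring a translation.} Let $\psi_1,\dots,\psi_{j_0}$ be a fixed partition of unity near the equator $\zeta=0$, subordinate to caps of radius $1/100$ centered on it. For $0<\alpha'<\delta'$, choose $\chi_0(\zeta)$ supported in $(-2\delta',\alpha')$, with $|\chi_0|+|\zeta\chi_0'|\le C$ and with $\chi_0(\zeta)+\chi_0(-\zeta)=1$ for $|\zeta|\le\delta'$. The functions $a_j=10\mu\,\zeta\chi_0\psi_j$ satisfy $|\nabla a_j|\le C\mu$, and
\[
\sum_j\big(a_j(v)-a_j(-v)\big)=10\mu\zeta\qquad\text{for }|\zeta|\le\delta'.
\]
Here and below $C$ depends only on $n$. Let $A_j$ be a shift by $a_j$, and put $\hat A_j=A_j\,\iota A_j\iota$ and $P_j=\hat A_1\cdots\hat A_j$. The map $P_{j_0}^{-1}$ moves the set
\[
\Omega=\{|\zeta|\le\delta'/2,\ |y|\le\mu/2\}
\]
off the support of $\Theta$. So the map
\[
R_0=\Theta P_{j_0}\Theta^{-1}P_{j_0}^{-1}=\prod_{j=1}^{j_0}P_{j-1}\big(\Theta\hat A_j\Theta^{-1}\hat A_j^{-1}\big)P_{j-1}^{-1}
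\]
equals $\tau=\tau_{1/M}$ on $\Omega$. Each factor is supported in $|y|\le C\mu$. We fix $\mu$ with $C\mu\le1/100$, and then fix $M$. The product
\[
R=(\tau^{M-1}R_0\tau^{1-M})\cdots(\tau R_0\tau^{-1})R_0=\hat K_1\cdots\hat K_m,\qquad m=Mj_0,
\]
equals $\tau_1$ on $\Omega$. Here the $\hat K_i$ are the conjugated factors of $R_0$. They commute with $\iota$.

The flow of $\chi(|y|)\zeta$ satisfies $|\dot v|\le C|\zeta|$. Every product of elementary maps used below contains at most $C$ factors $\Theta^{\pm1}$, and its other factors are translations and shifts. Up to an error that we can make arbitrarily small, such a product therefore changes $v$ by at most $C|\zeta|$, and multiplies $\zeta$ by a number in $[1/C,C]$. We refer to this as the \emph{direction bound}. In particular $\hat K_i=K_i\bar K_i$, where $\bar K_i=\iota K_i\iota$ and $K_i$ is supported over a strip $-C\delta'<\zeta<C\alpha'$ within $C\delta'$ of one of our caps.

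Take $\delta'=C\delta$ so large that $R^{-1}$ maps $\{|\zeta|\le\delta\}$ into $\{|\zeta|\le\delta'/4\}$. Since $R=\tau_1$ on $\Omega$ and $\tau_1S_1\tau_1^{-1}=S_2$, we get
\begin{equation}\label{eq:conj}
RS_1R^{-1}=S_2\quad\text{over }|\zeta|\le\delta .
\end{equation}

\emph{Step 2: the map $Q$.} Put $L_i=\hat K_1\cdots\hat K_i$ and
\[
q_i=L_{i-1}\big(K_iS_1K_i^{-1}S_1^{-1}\big)L_{i-1}^{-1},\qquad Q=q_m\cdots q_1 .
\]
For $q=KS_1K^{-1}S_1^{-1}$ we have $q^*=S_1^{-1}\bar KS_1\bar K^{-1}$. For small $h$ the maps $K$ and $S_1^{-1}\bar KS_1$ have disjoint supports, so $qS_1q^*=\hat KS_1\hat K^{-1}$. Hence
\[
q_i\,(L_{i-1}S_1L_{i-1}^{-1})\,q_i^*=L_iS_1L_i^{-1}.
\]
Thus $QS_1Q^*=RS_1R^{-1}$, and \eqref{eq:conj} gives \eqref{eq:main}.

\emph{Step 3: writing $q_i$ with operations.} If $\supp K_i$ misses $\supp S_1$, then $q_i=\Id$ and we omit it. Otherwise $K=K_i$ is supported in $|y|\le1/20$. Choose $\sigma_i\in SO(n)$ mapping the center of the corresponding cap to $v_*$, and mapping $e$ to $e_2$. Write $x=S_{\sigma_i}$. If $S=S_1$, then $x=S_1$. If $S=S_2$, then $x$ is a twist about $\sigma_i^{-1}e$. This unit vector makes an angle close to $\pi/4$ with the cap, so $x=\Id$ near $\supp K$.

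Let $a$ be equal to $3\zeta$ near the strip of $K$ and supported in a slightly larger strip. Split it by a partition of unity subordinate to the $\nu$-caps about the points $v_\beta$ of a maximal $\nu/2$-separated subset of its support. Let $A'_\beta$ be shifts by the summands, and let $A'$ be their product. Then $A'$ maps a neighborhood of $\supp K$ into $\{|y|>2\}$, off the support of $x$. So the map
\[
V=A'^{-1}x^{-1}A'x
\]
equals $x$ near $\supp K$. Consequently
\[
L_{i-1}\big(KVK^{-1}V^{-1}\big)L_{i-1}^{-1}=
\begin{cases}q_i&\text{if }S=S_1,\\ \Id&\text{if }S=S_2.\end{cases}
\]

Now $V$ is a product of the maps $V_\beta=A_\beta'^{-1}x^{-1}A'_\beta x$, each conjugated by a product of shifts. Define $X_\beta$ by \eqref{eq:X}, with $v_0=v_\beta$ and $\sigma=\sigma_i$. Take $Y$ so large that $Z$ moves a neighborhood of $\supp A'_\beta$ off $\supp x$. Then $X_\beta=x$ near $\supp A'_\beta$, and
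\[
V_\beta=\big(A_\beta'^{-1}X_\beta^{-1}A'_\beta\big)X_\beta .
\]
Conjugating these maps by $K$ is the same as conjugating them by $\hat K_i$. So we have obtained a product of operations, in which each $\beta$ occurs four times. Concatenating over $i$ gives $Q^-$.

For $Q^+$ we use $\iota q_i\iota=L_{i-1}(\bar K_iS_1^{-1}\bar K_i^{-1}S_1)L_{i-1}^{-1}$. We construct $V$ near $\supp\bar K_i$ in the same way, and exchange $V$ and $V^{-1}$. This proves (i). Part (ii) follows from the direction bound, once $\alpha'$, $\nu$ and the approximation errors are small compared with $\alpha$.

\emph{Step 4: separating the ports.} Divide the operations into groups, so that within each group $\sigma_i$ is the same and the points $v_\beta$ are $\Lambda_0\nu$-separated. The number of groups is bounded in terms of $n$ and $\Lambda_0$. The port directions lie within $1/50$ of $v_*$ and satisfy $|v\cdot e_2|\le C\delta$. In the $k$th group, compose $\sigma_i$ with the rotation of the $(e_1,e_2)$-plane by the angle $kC'\delta$, where $C'$ is large. This rotation fixes $0$ and $e$, so it does not change $S_\sigma$. Port directions from different groups are now at least $\delta$ apart. For small $\delta$ and $\nu$ this gives (iii).\qed

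\section{The guide and the hub}\label{sec:hub}

\begin{prop}\label{prop:guide}
For small $\delta$ there are $\alpha\in(0,\delta)$ and a non-trapping metric on $\R^n$, the \emph{guide}, which is Euclidean outside a finite cylinder of radius $3$ about $\R e$. It is invariant under $O(n-1)$ and under reflection in $e^\perp$. It contains two flat balls $C^\pm$ with Euclidean coordinates. There are points $p^\pm\in\R e$, within distance $1$ of the two ends of the cylinder, such that for lines $\gamma$ near the pencil:
\begin{enumerate}
\item[(a)] If $\zeta\ge\delta/2$, the geodesic leaving $C^-$ along $\gamma$ next runs through $C^+$ along $\gamma$.
\item[(b)] If the angle of $\gamma$ with $\pm e$ is within $1/20$ of $\pi/4$, the geodesic leaving $C^\pm$ along $\gamma$ leaves the cylinder along $p^\pm+\gamma$.
\item[(c)] If $\gamma$ lies over $E^\pm$, the geodesic leaving $C^\pm$ along $\gamma$ leaves the cylinder along $p^\pm+\Psi^\pm\gamma$.
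\end{enumerate}
In (b) and (c) it does not meet $C^+\cup C^-$ again. The map $\Psi^\pm$ preserves the pencil. On the pencil it is a diffeomorphism, independent of $\delta$, from a neighborhood of the equator onto a ring within $3\eta/2$ of $\pm e$. On beams of aperture $O(\delta)$, this map and its inverse are realized by sequences of weak cells.
\end{prop}

\subsection{The construction}
We use coordinates $(t,r\omega)\in\R\times\R^{n-1}$, with $\partial_t$ pointing along $e$. Everything will be even in $t$, so we describe $t\ge0$. Consider
\[
G=a^2dt^2+dr^2+b^2d\omega^2,
\]
and let $\ell$ be the momentum conjugate to $t$. Let $L\in2\pi\mathbb Z$ be large, and put $T=3L$.

For $t\le T$ the functions $a,b$ depend only on $r$. We take $a=\cos r$ and $b=\sin r$ where $\cos r\ge2\alpha$ and $r<\pi/2$. We continue them so that $a'\le0$, $b'>0$ and $b\le r$, with $a=\alpha$ and $b=r$ for $r\ge2$. The inner region is mapped locally isometrically to $\Sp^n$ by $(e^{it}\cos r,\omega\sin r)$. A geodesic with $|\ell|>2\alpha$ stays in this region and follows a great circle, while $|t|$ changes by $2\pi$ in each lap. The points of the axis with $t\in2\pi\mathbb Z$ all cover one point $p$, and a geodesic through them has $\ell=\zeta$.

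\emph{The end.} For $t\ge T$ we let $b$ increase to $r$, keeping $\partial_tb\ge0$ and $\partial_rb>0$. We require $a=\alpha$ and $b=r$ when $t\ge T+1$ or $r\ge3$. On the cone $r\le2(t-T)$ we require $b=r$ and $a=a(t)\le1$, with $a=1$ near the vertex. Near the vertex this is done by passing from $(\cos r,\sin r)$ to $(1,r)$ with a cutoff in $(t-T)/r$. Slightly further on, a convex combination depending on $t$ completes the change of $b$. The metric $G$ is $C^{1,1}$ at the vertex and smooth elsewhere. It is flat on the cone. Outside the cylinder it is Euclidean in the coordinates $(\alpha t,r\omega)$, and the rays from the vertex appear to come from a point $p^+$.

\emph{The deflector.} Put $d_0=1/10$ and $t'=t-L$. Let $\rho$ be the distance from the point $t'=d_0$ of the axis. Let $k\ge0$ be smooth and supported in $[d_0+w,d_0+2w]$. The integral of $k(\rho)d\rho^2$ along a great circle at distance $x$ from that point is
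\[
V(x)=2\int k(\rho)\Big(1-\frac{\sin^2x}{\sin^2\rho}\Big)_+^{1/2}d\rho ,
\]
which is non-increasing in $x$. Normalize $k$ by $V'(d_0)=-20$. Then $\int k=O(\sqrt w)$, and we fix $w$ so small that $V\le1/200$. Choose $0\le\chi(t')\le1$, supported in $(-\delta w/4,d_0/2)$ and equal to $1$ on $[-\delta w/8,d_0/4]$, with $\chi'\ge-100$. We add to $G$ the tensor $\alpha q$, where
\[
q=\chi(t')\,k(\rho)\,d\rho^2 ,
\]
and $\alpha$ is small in terms of $\delta$.

Along a geodesic, $\dot\ell=\frac\alpha2(\partial_tq)(\dot\gamma,\dot\gamma)$ in this part of the guide. The slices $t=\mathrm{const}$ are totally geodesic for $G$. For a geodesic in a slice, the distance $x$ decreases when the slice moves towards $t'=d_0$. Therefore a geodesic that meets $\supp q$ with $\ell=0$ gains, during its whole crossing of $\{r\le1\}$, the momentum
\begin{equation}\label{eq:kick}
\frac\alpha2\,\partial_t\big(\chi V(x)\big)+O(\alpha^2)\ \ge\ -\frac\alpha4+O(\alpha^2)\ >\ -\frac\alpha2 .
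\end{equation}

Now consider geodesics starting from the point $t'=0$ of the axis. Those with $\zeta\le-\delta/2$ reach the shell $\supp k$ only where $t'<-\delta w/4$. Those with directions as in (b) reach it only where $t'>d_0/2$. So both kinds miss $q$. Those with directions in $E^+$ cross the shell once, where $\chi=1$. They undergo a twist about its center, by half the angle \eqref{eq:angle}. For $\zeta=0$ the gain in $\ell$ is $-\frac\alpha4V'(d_0)+O(\alpha^2)=5\alpha+O(\alpha^2)$. For small $\delta$ it is therefore at least $4\alpha$ on all of $E^+$. These geodesics continue with $\ell\ge3\alpha$.

\emph{Narrowing the band.} Consider great circles in a two-sphere containing the axis. Describe each by its unit pole $N\in\R^3$, in coordinates in which the axis is $(\cos t,\sin t,0)$. Then $\ell=N_3$, the pencil is $N_1=0$, and the equatorial direction is $N=(0,1,0)$. A twist about a point $c$ of the axis rotates $N$ about $c$ by an angle depending on $N\cdot c$.

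Let $c_\pm=(\cos d_0,\pm\sin d_0,0)$, and define $\xi$ by $1-2\xi\cos d_0=\eta$. Within $N_3\ge0$, first rotate about $c_+$ by a constant angle and then rotate about $c_-$, so that $(N_1,N_2)$ moves along the two chords
\[
(0,1)\longrightarrow(\xi\sin d_0,\,1-\xi\cos d_0)\longrightarrow(0,\eta).
\]
After the first rotation the pencil is tangent to the circle over the first chord, so $N\cdot c_-$ is a local coordinate on it. We can thus choose the second angle as a smooth function of $N\cdot c_-$ so that a neighborhood of the equator in the pencil returns to the pencil. Let $W$ be this product of two twists. It does not depend on $\delta$, and it maps that neighborhood diffeomorphically onto a ring of radius close to $\eta$.

On $E^+$ the deflector has already performed a small part of the first twist. Cut off the rest of the first twist near $|N\cdot c_+|=\sin d_0$, and the second twist near $|N\cdot c_-|=\eta\sin d_0$. Split each into $m$ equal parts. Place the corresponding lenses in successive laps in $L<t<2L$. Their profiles are $O(1/m)$. Since $\ell$ is concave along chords, the geodesics from $E^+$ keep $\ell\ge3\alpha$ between the lenses, and they undergo $W$ in total. The geodesics in (b) have $|N\cdot c_\pm|$ close to $\sin d_0/\sqrt2$, so these twists fix them.

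\emph{The cores.} Put a core of small radius $r_0$ at $t=L$; its flat part is $C^+$. Put anticores at $t=0$ and $t=2L$. We also need the incoming half of a core at $t=T$. In the coordinates $z=(t-T,r\omega)$, both $G$ and the core metric are Euclidean up to $O(|z|^2)$, with first derivatives $O(|z|)$. The flat coordinates of the core are $z+O(|z|^3)$. Interpolate between the two coordinate systems, and use a partition of unity at the scale $r_0$. This changes $G$ by $O(r_0)$ in $C^1$, to a smooth metric that equals the core metric on the cone $r\le2(T-t)$ near the vertex, and is flat on the union of the outgoing cone and a small ball.

From one core to the next the twists about $p$ compose to $HH^{-2}H=\Id$. This gives (a) and (b), and it gives (c) with $\Psi^+=H^{-1}WH$. To realize $W^{\pm1}$ by a cell, let a geodesic run through successive copies of the sphere. The first and last carry a core of fixed radius, and the others carry lenses for small fractions of the two twists. This defines tubes that do not depend on $\delta$, and they realize $(\Psi^+)^{\pm1}$ up to twists about the origin. Slots supply these twists.

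\subsection{The non-trapping property}
The next lemma completes the proof of Proposition~\ref{prop:guide}.

\begin{lmn}
Fix $\delta$, and then a small $\alpha$. The guide is non-trapping if $m$ and $L$ are large and $r_0$ is small.
\end{lmn}

\begin{proof}
If the guide traps a geodesic, then the complete geodesics that stay in the cylinder form a nonempty compact invariant set. On one of them $|t|$ attains its maximum, and by symmetry we may assume that $t\ge0$ there. Suppose this happens for a sequence with $m,L\to\infty$ and $r_0\to0$. Translate in $t$ and pass to a limit. The metrics converge locally in $C^1$ to one of three models: the product metric, the product with an end, or the product with the deflector. In the model we get a complete geodesic with $r\le3$ on which $t$ attains its maximum $t_0$.

In the first two models,
\[
\dot\ell=a\,\partial_ta\,\dot t^2+b\,\partial_tb\,|\dot\omega|^2\ge-C\ell^2 .
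\]
As $\ell=0$ at the maximum, $\ell\ge0$ from then on, so the geodesic stays in the slice $t=t_0$. Since $\partial_rb>0$, it escapes to $r=\infty$. This is a contradiction.

In the third model the same happens unless the geodesic reaches $\supp q$, still with $\ell=0$ and $t=t_0$. Follow it in both directions until $r=1$. On this interval $t=t_0+O(\alpha)$ and $\ell=O(\alpha)$. By \eqref{eq:kick}, after reversing the geodesic if necessary, it reaches $r=1$ with $\dot r>0$ and $\ell>-\alpha/4$. Afterwards
\[
\dot r^2=1-\ell^2/a^2-j^2/b^2,
\]
where $\ell$ and the angular momentum $j\le1/4$ are constant. If $\ell\le\alpha/2$, then $\dot r$ has a positive lower bound and the geodesic escapes. If $\ell>\alpha/2$, then $r$ increases at least until $\cos r=4\ell$. Meanwhile $t$ increases by at least $\int\ell\cos^{-2}r\,dr=1/4+O(\alpha)$, so it exceeds $t_0$. Both cases are impossible.
\end{proof}

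\subsection{The ports}
Let $v_j$ be $\Lambda_0\nu$-separated directions within $1/30$ of $v_*$. Put $R=100/c_0$. For each $j$ place rewinders of aperture $40\nu$ on the segments from $p^--Rv_j$ to $p^-$ and from $p^+$ to $p^++Rv_j$. Put an inverse collimator at the start of the first, and a collimator at the end of the second. The rays continuing these segments outwards are the \emph{in-port} and the \emph{out-port} number $j$.

Also place rewinders of aperture $2\eta$ and length $4R/c_0$ on the axis, starting at $p^\pm$ in the directions $\pm e$, each followed by a collimator. They give the two \emph{band ports}. The guide with all these additions is the \emph{hub}. For a line, let $J=y_1v_2-y_2v_1$ be its angular momentum in the $(e_1,e_2)$-plane.

\begin{lmn}\label{lmn:hub}
There is $\Lambda_0$, depending only on $n$, such that for small $\nu$ and all sufficiently small collimators the hub is non-trapping and has the following property.
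\begin{enumerate}
\item[(H)] Suppose that a geodesic arrives along a line with direction within $\nu$ of $v_j$, at distance $d$ from $p^-$, and with $J\ge d/2-\nu$. Then it leaves either with $J>\nu$, or with direction at distance less than $\Lambda_0\nu/3$ from $v_j$.
\end{enumerate}
\end{lmn}

\begin{proof}
Consider the parts belonging to the out-ports. For large $\Lambda_0$ the rewinders have disjoint supports, so together they are a perturbation of size $O(\nu)$ in $C^1$. The collimators have strength $O(\nu)$ and shrink to points of the sphere $|z-p^+|=R$. A geodesic running from one collimator to another arrives at an angle of at least $\Lambda_0\nu/4-O(\nu)$ with this sphere. For large $\Lambda_0$ it still points outwards after the second collimator, and it leaves. So these parts form a piece of strength $O(\nu)$, which changes $J$ by $O(\nu)$. The constants depend only on $n$.

Together with the axial rewinder and its collimator, they form a piece of strength $O(\eta)<1/10$. We call it the upper group. It lies in the convex set where $z-p^+$ has height $\ge50$ and makes an angle $\le55^\circ$ with $e$. The lower group is similar. A segment from the cylinder or from the lower group to the upper group makes an angle $\le60^\circ$ with $e$. After crossing the upper group the geodesic is still rising, so it escapes. Hence the hub is non-trapping, and a geodesic makes at most two crossings of groups.

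The guide and the axial parts conserve $J$ by symmetry. So the hub changes $J$ by at most $C\nu$. If the geodesic in (H) leaves with $J\le\nu$, then $d\le C\nu$. In that case it passes the lower group within $O(\nu)$ of the line $p^-+\R v_j$. For small $\nu$, properties (a) and (b) apply, and the guide merely translates it by $p^+-p^-$. It then leaves the upper group with direction within $C\nu$ of $v_j$. It suffices to take $\Lambda_0>3C$.
\end{proof}

\section{The non-trapping metric}\label{sec:network}

Take $\Lambda_0$ from Lemma~\ref{lmn:hub}. Fix, in this order, $\delta$, the guide with its constant $\alpha$, the number $\nu$, and the operations of Proposition~\ref{prop:algebra}. Build the hub on their port directions. We will then choose, in this order, a large scale $\lambda$, a grafting radius $\varepsilon_1$, the size $\varepsilon_2$ of all collimators, a unit of length $s$, and the profile $h$.

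\subsection{The two chains}\label{sec:chains}
From now on the maps of Section~\ref{sec:algebra} act on lines measured in the unit $s$. Let $B_1,B_2\subset C^-$ be the balls of radius $s\mu/3$ centered at $0$ and $se$. Let $B_3,B_4\subset C^+$ be the balls with the same coordinates. In the metric $g_i$ of Theorem~\ref{thm:lens}, lines undergo $S=S_i$ in $C^-$ and $S^{-1}$ in $C^+$.

Let $r_1$ be half the radius of $C^-$, and take $D=r_1/s$. By \eqref{eq:Z}, the lens for $Z$ then has a fixed position and size, and its profile tends to zero in $C^\infty$ as $s\to0$. For each operation $LX^{\pm1}L^{-1}$, place in $C^-$ the lens for $\sigma Z^{\pm1}\sigma^{-1}$. These lenses lie in disjoint narrow cones about the port directions. Rotate the frames at the two ports of the operation by $\sigma$. By (a) and (b), the hub then acts between these ports as a cell realizing $S_\sigma^{-1}Z^{\pm1}S_\sigma$. One further slot, for $Z^{-1}$ after it or for $Z$ before it, gives $X^{\pm1}$.

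The lines over $E^\pm$ come out of a band port transformed by $\Psi=\Psi^\pm$. To apply an operation to them, we use cells that realize the following maps in order:
\begin{enumerate}
\item a fold about $\Psi(v_0)$, with a hole of size $O(\delta)$ containing the image under $\Psi$ of a neighborhood of the directions in the support of the operation;
\item $\Psi^{-1}$;
\item $L^{-1}$, letter by letter;
\item a fold about $v_0$ with hole $11\nu$;
\item $X^{\pm1}$, using the hub as just described;
\item the inverses of (4), (3), (2) and (1).
\end{enumerate}
By Proposition~\ref{prop:algebra}(ii) such a hole exists, and the beam has aperture $O(\delta)$ between the elementary factors in (3). So all cells other than the hub are weak.

A fold is injective and is the identity in its hole. So it does not move any line into, or out of, the support of the map that it conjugates. Hence (4), (5) and the inverse of (4) compose to $X^{\pm1}$, and the whole list composes to the operation conjugated by $\Psi$.

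Concatenating these lists gives two finite \emph{chains} of cells, starting at the two band ports. Each pair of ports of the hub occurs exactly once in them. Fix $Y_1\ge2$, independent of $s$, so large that $|y|\le Y_1$ on the image under $L$ of every line over the $10\nu$-cap that lies within $2Y+2$ of the origin, for every operation. Lines that start with $|y|\le(Y_1+1)s$ stay within $O(s)$ of the pencil at every stage, where now the constant may depend on all choices other than $s$. The number of slots therefore does not depend on $s$. Only the pieces inserted in them do.

\subsection{The links}
Enclose the hub and each cell in a ball of a common large radius $R_1$, so that the lines of their ports pass within $R_1/4$ of the centers. Leave the hub at the origin. Move the other balls so that their centers are $\lambda e_1,2\lambda e_1,\dots$ and their incoming beams point along $e$. All ports then make an angle of at least $30^\circ$ with $\R e_1$.

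We join each exit frame in a chain to the next entry frame by a polygon with four vertices. Its first and last edges run along the two ports. Choose these polygons first in the limiting picture, scaled by $1/\lambda$, in which the balls are points. The first and last edges are short and of generic length, and the two middle vertices are generic. Since $n\ge3$, the polygons are embedded and disjoint, and they avoid the centers, except at their ends. Moreover, the plane of the two edges at a vertex contains no center or vertex other than that vertex and its two neighbors. The one possible exception is a vertex on the opposite port of a neighboring center.

For large $\lambda$, round each corner by a smooth strictly convex planar arc in the unit ball about the vertex. We call the resulting oriented curves \emph{links}. The plane of an arc misses all the balls, large or unit, other than those just listed. In the exceptional case, a segment joining the two unit balls passes through the interior of the large ball between them.

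At the hub we impose one more, open, condition. Let the arc next to a port with direction $v_j$ lie in the plane spanned by $v_j$ and a unit vector $w\perp v_j$. A tangent line to this arc at distance $d$ from $p^\pm$ has
\[
J=\pm d\,\big((v_j)_1w_2-(v_j)_2w_1\big),
\]
with a sign that is constant along the arc. We choose $w$ close to $e_2$ or $-e_2$ so that, for tangent lines oriented along the link,
\begin{equation}\label{eq:signs}
J\ge d/2\ \text{ at the in-ports},\qquad J\le0\ \text{ at the out-ports}.
\end{equation}
At the band ports the plane of the arc contains the axis, so $J=0$.

Along each link graft, with radius $\varepsilon_1$, a closed geodesic of the Zoll sphere scaled to the length of the link. Twist the normal frame within one of the arcs so that the exit frame is carried to the entry frame. For large $\lambda$ the metric is unchanged near all the large balls. The link reproduces exactly every line close enough to its axis. If $\varepsilon_2$ is small in terms of $\varepsilon_1$, the collimator makes the beam that close, and the inverse collimator restores it. So the link with its two collimators realizes the identity on a neighborhood of the pencil over the cap of the beam. For small $s$ the chains therefore work as described in Section~\ref{sec:chains}.

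\begin{prop}\label{prop:network}
Let $\lambda$ be large and then $\varepsilon_1$ small. Fill the ball of the hub with any piece satisfying (H), and the other balls with any pieces of strength $<1/10$. Then the resulting metric on $\R^n$ is non-trapping.
\end{prop}

\begin{proof}
We first describe the geodesics outside the balls as $\varepsilon_1\to0$. The metrics converge uniformly to the Euclidean metric. The Christoffel symbols are bounded, and they tend to zero locally uniformly away from the arcs. So geodesic segments subconverge in $C^1$ to unit speed $C^{1,1}$ curves that are straight off the arcs. Such a curve is also straight where it meets an arc transversally.

If the curve is tangent to an arc, it follows the arc over an interval, possibly a point, and continues along tangent rays. Such a ray lies in the plane of the arc and does not meet the arc again. By general position, and because consecutive planes meet only along their common edge, there are three possibilities. The ray runs along that edge to the next arc of the same link. Or the arc is the last one in the direction of travel, and the ray meets the ball at that end of the link. Or the ray goes to infinity without meeting a ball or being tangent to an arc.

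It follows that for small $\varepsilon_1$ no geodesic stays forever in a bounded set outside the balls. It also follows that every segment from a ball to a ball is $C^1$-close to a curve of one of two types. A \emph{direct} segment is straight, joins different balls, and has direction close to $\pm e_1$. A \emph{guided} segment runs through one whole link, forwards or backwards, and begins and ends on tangent lines of its outer arcs. At the balls its direction is within $O(R_1/\lambda)<\nu/2$ of the direction of the port or its opposite. None of this depends on the fillings.

Suppose that there is a complete bounded geodesic. The fillings are non-trapping, so it consists of a doubly infinite sequence of such segments. Suppose that one of them is direct, and orient it along $+e_1$. It enters a cell and leaves it with direction nearly within $1/10$ of $e_1$. The next segment can then only be direct, again along $+e_1$. This cannot continue forever. So all the segments are guided, and after reversing time we may assume that one runs forwards.

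If a forward segment enters a cell, the geodesic leaves with direction close to $e$. So the next segment runs forwards along the outgoing link of that cell. If a forward segment enters the hub at the in-port $j$, then (H) applies by \eqref{eq:signs}. Every guided segment leaving the hub has $J\le\nu$, again by \eqref{eq:signs}, because reversal changes the sign of $J$. So the geodesic leaves with direction within $\Lambda_0\nu/3$ of $v_j$, and the next segment runs forwards from the out-port $j$. In both cases the geodesic advances by one step along a chain. The chains are finite, which is a contradiction.
\end{proof}

Fix $\lambda$, $\varepsilon_1$, $\varepsilon_2$, and then a small $s$, and fill the slots. The cells remain weak. The lenses for the maps $Z$ are a $C^\infty$-small perturbation of the hub, which preserves both (H) and the non-trapping property. This defines the non-trapping metric $g_0$. For the same reason $g_1$ and $g_2$ are non-trapping when $h$ is small. Let $M$ be a Euclidean ball containing the whole construction in its interior.

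\subsection{Proof of Theorem~\ref{thm:lens}}
Fix a geodesic $\gamma_0$ of $g_0$. We show that $g_1$ and $g_2$ have the same exit points and exit directions near $\gamma_0$, for all small $h$. By compactness this gives the same conclusion for all geodesics.

The three metrics differ only in $B_1,\dots,B_4$. We group the finitely many passages of $\gamma_0$ through these balls into blocks of consecutive passages. We show that across each block, nearby lines are transformed by the same map for $g_1$ as for $g_2$. This property is preserved by reversal.

Call a passage of $\gamma_0$ through $C^\pm$ \emph{primary} if its line has $|\zeta|\le\Lambda\delta$ and $|y|\le Y_1s$. If the line lies over $E^\pm$, the geodesic continues through the corresponding chain, which applies $Q^\pm(S)$. If the reversed line lies over $E^\pm$, the geodesic has come through that chain backwards, which applies $Q^\pm(S)^*$. Here we omit the fixed map $\Psi^\pm$ at the far end of the chain. We attach these runs through the chains to the passage.

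\emph{Primary passages with $|\zeta|<\delta$.} The block consists of the passage and its attached runs. If a run is absent, the corresponding map is the identity near the line, by Proposition~\ref{prop:algebra}(ii). So in $C^-$ the block acts by $Q^-(S)\,S\,Q^-(S)^*$. By Proposition~\ref{prop:algebra}(i) this equals $S_2$ for both metrics. In $C^+$ the block acts by $Q^+(S)\,S^{-1}Q^+(S)^*$. This is the conjugate of the previous map by $\iota$, so it equals $S_2^{-1}$ for both metrics.

\emph{Primary passages with $\delta\le|\zeta|\le\Lambda\delta$.} Orient the geodesic so that $\zeta>0$. By (a) it passes through $C^-$ and then $C^+$, and runs are attached at both ends. This block acts by
\[
Q^+(S)\,S^{-1}S\,Q^-(S)^* ,
\]
which is the identity for both metrics.

\emph{The remaining passages.} These have $|\zeta|>\Lambda\delta$. Up to reversal, each is part of a crossing from $C^-$ to $C^+$, by (a). If the crossing meets none of the lenses for the maps $Z$, it acts by $S^{-1}S=\Id$. It then forms a block by itself, unless it already lies in an attached run. Suppose instead that it meets the lens belonging to an operation. For $g_0$ all operations are the identity. So by Proposition~\ref{prop:algebra}(ii) and the choice of $Y_1$, the line of the crossing is the one that the chain produces at this port from some line over $E^\pm$ with $|y|\le Y_1s$. By uniqueness of geodesics, the crossing lies in a run attached to a primary passage.

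A run contains no primary passage. Each of its crossings determines a port, hence a position in a chain, and hence the primary passage from which the run started. So the blocks are disjoint, and they contain every passage through the four balls. This proves that $g_1$ and $g_2$ have the same exit points and directions.

By the first variation formula, these data determine the differential of the length, as a function on the connected set of inward directions. The two lengths agree for geodesics that stay near $\partial M$. So they agree for all geodesics.

Finally, suppose that an isometry from $(M,g_1)$ to $(M,g_2)$ fixes $\partial M$. The complement of the four balls is connected, and the metrics agree there. So the isometry is the identity on this complement, and it maps $B_1$ to itself. On $B_1$ the metric $g_2$ is flat. The metric $g_1$ has sectional curvature $(1-(1+h)^{-2})/\rho_1^2$ in planes tangent to the spheres about the center. Hence $h=0$.\qed

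\subsection{Proof of Theorem~\ref{thm:linear}}
Apply Theorem~\ref{thm:lens} with the profile $\epsilon h$, where $h=-\rho f_0'(\rho)$, and differentiate at $\epsilon=0$. The derivative of the length of a geodesic is $\frac12I\dot g_i$, plus a term determined by the variation of its exit point. The lens data agree, so $I(\dot g_1-\dot g_2)=0$. In Euclidean coordinates $z$ about the center of one of the balls,
\[
h(\rho)\,d\rho^2=f_0\,g_0-d^s(f_0\,z\cdot dz).
\]
So $\dot g_1-\dot g_2$ equals $2fg_0$ up to a potential tensor, and $If=0$.

For even $m>0$, the symmetric tensor $fg_0^{m/2}$ has the same transform as $f$. Suppose that it equals $d^su$, with $u|_{\partial M}=0$. Outside the four balls, $u(\dot\gamma,\dots,\dot\gamma)$ is constant along geodesics. At each point it is a polynomial in $\dot\gamma$. So $u$ vanishes at any point from which an open set of directions leads, avoiding the balls, to $\partial M$ or to zeros of $u$. Thus $u=0$ on the connected complement of the balls. The Euclidean X-ray transform of $f_0$ then vanishes, so $f_0=0$. Hence the tensors $fg_0^{m/2}$ span an infinite-dimensional space modulo potential tensors.\qed

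\end{document}
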